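\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\osc}{\operatorname*{osc}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Harnack inequality for orthotropic equations]{Harnack inequality and Liouville theorem for orthotropic equations: the sharp range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider nonnegative solutions of $\sum_{i=1}^n(|u_{x_i}|^{p_i-2}u_{x_i})_{x_i}=0$ with arbitrary exponents $1<p_1\le\dots\le p_n$. We prove that the intrinsic Harnack inequality, a gradient estimate of Cheng--Yau type, and the one-sided Liouville theorem are each equivalent to the condition $\sum_i(1/p_i-1/p_n)<1-1/p_n$. If this condition holds and $\sum_i1/p_i>1$, we also show that the fundamental solution is unique and self-similar, obtain two-sided bounds for it, and classify the isolated singularities of nonnegative solutions. The proofs combine a scale invariant gradient bound, derived from a Caccioppoli inequality and a mixed-direction estimate, with an analysis of the capacitary potential of a cube.
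\end{abstract}

\maketitle

\section{Introduction}

This paper concerns nonnegative local minimizers of the orthotropic functional
\[
\mathfrak F(u;\Omega):=\sum_{i=1}^n\frac1{p_i}\int_\Omega|u_{x_i}|^{p_i}\,dx,
\qquad 1<p_1\le\dots\le p_n<\infty,
\]
on an open set $\Omega\subset\R^n$, $n\ge2$. Its Euler--Lagrange equation, also called the anisotropic $p$-Laplace equation, is
\begin{equation}\label{PDE}
\operatorname{div}A(\nabla u)=0,\qquad A_i(\xi):=|\xi_i|^{p_i-2}\xi_i .
\end{equation}

\begin{definition}
A \emph{solution} in $\Omega$ is a function $u\in L^\infty_{\loc}(\Omega)$ with $u_{x_i}\in L^{p_i}_{\loc}(\Omega)$ for every $i$, such that
\[
\int_\Omega A(\nabla u)\cdot\nabla\zeta\,dx=0\qquad\text{for all }\zeta\in C_0^\infty(\Omega).
\]
\end{definition}

Local boundedness is part of the definition because of the examples of Giaquinta and Marcellini \cite{Gia,Mar}. It is automatic under condition \eqref{range} below, see \cite{FS}. Solutions are locally Lipschitz (Proposition~\ref{prop:grad}), and we always take the continuous representative.

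When the exponents are equal, nonnegative solutions satisfy the Harnack inequality of Serrin and Trudinger \cite{Ser,Tru}. For different exponents even the strong minimum principle may fail. For instance, if $(p_1,p_2)=(2,4)$ and $f>0$ solves $f''+24f^3=0$ near the origin, then $f(x_1)(x_2)_+^2$ is a solution. The reason is that multiples of solutions are no longer solutions. The equation is invariant only if, when $u$ is divided by $k$, each $x_i$ is divided by $k\rho^{-1/p_i}$ for some $\rho>0$. A Harnack inequality must therefore be formulated in the \emph{intrinsic boxes}
\[
\mathcal Q(x_0;k,\rho):=\big\{x:\ |x_i-x_{0,i}|<k\rho^{-1/p_i},\ i=1,\dots,n\big\},\qquad k=u(x_0).
\]

The exponents for which such an inequality holds have been known only in part; see \cite{DGV,CSV} for background. Liao, Skrypnik and Vespri \cite{LSV} and Ciani, Skrypnik and Vespri \cite{CSV} treated equations with just two exponents, $2$ and $p<2$, allowing measurable coefficients in the singular part. If $p$ occurs in $l$ directions, their range is $p+l(p-2)>0$. Ciani, Mosconi and Vespri \cite{CMV} proved an intrinsic Harnack inequality for the parabolic version of \eqref{PDE} when $2<p_i<\bar p(1+1/n)$, where $\bar p$ is the harmonic mean of the $p_i$. Their result applies to stationary solutions, and Liouville theorems are derived from it in \cite{CG}. A nondivergence approach, for $p_i\ge2$ and under a restriction on the exponents, is proposed in \cite{BK}. To our knowledge the optimal range had not been determined, either for the Harnack inequality or for the Liouville theorem. Our main result determines it for both.

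\begin{theorem}\label{thm:main}
Let $n\ge2$ and $1<p_1\le\dots\le p_n<\infty$. The following are equivalent.
\begin{itemize}
\item[(i)] The exponents satisfy
\begin{equation}\label{range}
\sum_{i=1}^n\Big(\frac1{p_i}-\frac1{p_n}\Big)<1-\frac1{p_n}.
\end{equation}
\item[(ii)] There is $c>0$ such that every nonnegative solution $u$ in a box $\{|x_i-x_{0,i}|<r_i,\ i=1,\dots,n\}$ that is differentiable at $x_0$ satisfies
\begin{equation}\label{CY}
\sum_{i=1}^n|u_{x_i}(x_0)|^{p_i}\le c\sum_{i=1}^n\Big(\frac{u(x_0)}{r_i}\Big)^{p_i}.
\end{equation}
\item[(iii)] There are $c\ge1$ and $\sigma\in(0,1)$ such that, for all $k,\rho>0$, every nonnegative solution $u$ in $\mathcal Q(x_0;k,\rho)$ with $u(x_0)=k$ satisfies
\[
c^{-1}u(x_0)\le u\le c\,u(x_0)\qquad\text{in }\mathcal Q(x_0;\sigma k,\rho).
\]
\item[(iv)] Every nonnegative solution in $\R^n$ is constant.
\end{itemize}
\end{theorem}

Estimate \eqref{CY} is the orthotropic form of the bound $|\nabla\log u|\le c/r$ for positive harmonic and $p$-harmonic functions \cite{CY,WZ}. Condition \eqref{range} always holds if $n=2$ or $\bar p\ge n$. If $\bar p<n$, it reads
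\[
p_n<p_*:=\frac{\bar p\,(n-1)}{n-\bar p}.
\]
For the exponents of \cite{CSV} it reduces to $p+l(p-2)>0$, which is thus necessary.

The borderline case $p_n=p_*$ belongs to the negative side, and one instance of it is explicit. Let $n=4$ and $(p_1,\dots,p_4)=(2,2,2,4)$. Write $\varrho=|(x_1,x_2,x_3)|$ and define $w\ge0$ by $we^{3w}=e^{2x_4}\varrho^2$. Then
\[
u=(1+w)\,e^{x_4-3w/2}
\]
is a positive, real analytic, nonconstant solution in $\R^4$. Indeed, with $y=\sqrt w$ we have $u=(y+y^3)/\varrho$ and $u_{x_4}=y/\varrho$, and
\[
(u_{x_4}^3)_{x_4}=\frac{3y^3}{(1+3y^2)\varrho^3}=-(u_{x_1x_1}+u_{x_2x_2}+u_{x_3x_3}).
\]

The exponent $p_*$ is familiar from equations with measure data \cite{BGM}. For $p_n<p_*$, existence and upper bounds for fundamental solutions were obtained in \cite{NSS,CV}. Our second result adds the matching lower bound, uniqueness, and the classification of singularities, as known for the $p$-Laplacian from \cite{Ser,KV}. Put
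\begin{equation}\label{gauge}
\beta_i:=\frac{p_*}{p_i}-1,\qquad \|x\|:=\max_i|x_i|^{1/\beta_i},\qquad D_rx:=(r^{\beta_1}x_1,\dots,r^{\beta_n}x_n).
\end{equation}
If $0\in\Omega$, the \emph{flux} of a solution $u$ in $\Omega\setminus\{0\}$ is
\[
\gamma(u):=\int_\Omega A(\nabla u)\cdot\nabla\eta\,dx,\qquad \eta\in C_0^\infty(\Omega),\quad\eta=1\text{ near }0 .
\]
It does not depend on $\eta$.

\begin{theorem}\label{thm:sing}
Assume $\bar p<n$ and $p_n<p_*$.
\begin{itemize}
\item[(a)] There is exactly one nonnegative solution $\Gamma$ in $\R^n\setminus\{0\}$ that has flux $1$ and tends to $0$ at infinity. It satisfies
\[
\Gamma(D_rx)=r^{-1}\Gamma(x),\qquad c^{-1}\|x\|^{-1}\le\Gamma(x)\le c\|x\|^{-1}.
\]
\item[(b)] Let $u$ be a nonnegative solution in a punctured neighborhood of $0$. Then $\gamma(u)\ge0$. If $\gamma(u)=0$, then $u$ extends to a solution across $0$. If $\gamma(u)=\lambda^{n-1}$ with $\lambda>0$, then
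\[
\lim_{x\to0}\frac{u(x)}{\lambda\Gamma(x/\lambda)}=1 .
\]
\end{itemize}
\end{theorem}

Both theorems rest on a gradient bound that respects the two-parameter scaling of \eqref{PDE}. The Lipschitz continuity of bounded solutions is not new, see \cite{Lie,BB,BBL}, but we need it in this quantitative form for all exponents and we include a proof. One of its steps resembles the mixed-direction Caccioppoli inequalities of Bousquet, Brasco, Leone and Verde \cite{BBLV}, which Lee, Ok and Stroffolini \cite{LOS} carried over to integrands without homogeneity. Where $u_{x_j}$ is large, the differentiated equation is only known to be elliptic in the direction $x_j$. The other directions are recovered by reading $(u_{x_j})_{x_i}$ as $(u_{x_i})_{x_j}$. The inequalities of \cite{BBLV,LOS} contain weights that are unbounded for exponents below $2$. We avoid such weights by integration by parts, as is customary for subquadratic problems, and we use the exchange of derivatives in integrated form. Exponents on both sides of $2$ can then be treated together.

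The gradient bound shows that a large value of a solution persists on an intrinsic box. When $p_n<p_*$, this box is large enough to contain a superlevel set of a fundamental solution, and comparison gives the Harnack inequality. Here we use the point selection of Krylov and Safonov \cite{KS}, and a source solution serves as a barrier as in \cite{CMV}. When $p_n\ge p_*$, the same gradient bound shows that the capacitary potential of a cube cannot decay in a doubling manner along the $x_n$-axis. A rescaling in the spirit of \cite{PQS} then produces a nonconstant entire solution.

Section~\ref{sec:prelim} fixes the notation, and Section~\ref{sec:reg} introduces the approximating equations. The gradient bound is proved in Section~\ref{sec:cacc}, and the barrier is constructed in Section~\ref{sec:pot}. Sections~\ref{sec:main} and~\ref{sec:sing} contain the proofs of Theorems~\ref{thm:main} and~\ref{thm:sing}.

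\section{Preliminaries and notation}\label{sec:prelim}

We write
\[
q:=p_n,\qquad s:=\sum_{i=1}^n\frac1{p_i}=\frac n{\bar p},\qquad E(\xi):=\sum_{i=1}^n|\xi_i|^{p_i}=A(\xi)\cdot\xi .
\]
For $\mathbf r=(r_1,\dots,r_n)$, $Q_{\mathbf r}(x_0)$ is the open box with center $x_0$ and half-sides $r_i$. If all $r_i$ equal $r$ we write $Q_r(x_0)$, and we omit the center when it is the origin. The letter $c$ denotes constants depending only on $n$ and the exponents, unless further dependence is indicated. Constants denoted by $C$ may also depend on the objects fixed in a proof.

\subsection{Scaling and comparison}
If $u$ is a solution and $k,\rho>0$, then so is
\begin{equation}\label{scale}
v(y):=k^{-1}u\big(x_0+(k\rho^{-1/p_1}y_1,\dots,k\rho^{-1/p_n}y_n)\big),
\qquad v_{y_i}=\rho^{-1/p_i}u_{x_i}.
\end{equation}
The cube $Q_1$ corresponds to $\mathcal Q(x_0;k,\rho)$. In particular, $u_\lambda(x):=\lambda u(x/\lambda)$ is a solution for $\lambda>0$, and $\gamma(u_\lambda)=\lambda^{n-1}\gamma(u)$.

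Set $\mathcal D(\xi,\xi'):=(A(\xi)-A(\xi'))\cdot(\xi-\xi')$. This function is continuous and is positive for $\xi\ne\xi'$. Hence, for all $\tau,L>0$,
\begin{equation}\label{mono}
|\xi-\xi'|\le\tau+c(\tau,L)\,\mathcal D(\xi,\xi')\qquad\text{if }|\xi|,|\xi'|\le L .
\end{equation}

By mollification, every compactly supported $\zeta\in W^{1,1}(\Omega)$ with $\zeta_{x_i}\in L^{p_i}$ is an admissible test function. Testing with $(u-v-\epsilon)_+$ gives the \emph{comparison principle}: if $u,v$ are solutions in $\Omega$ and $\{u>v+\epsilon\}\Subset\Omega$ for every $\epsilon>0$, then $u\le v$.

\subsection{The Sobolev inequality}
Suppose that $s>1$, that is, $\bar p<n$. Then
\begin{equation}\label{pstar}
p_*=\frac{n-1}{s-1},\qquad p_*-1=\frac{n-s}{s-1}=sp_*-n .
\end{equation}
Let $X$ be the reflexive Banach space of all $v\in L^{n/(s-1)}(\R^n)$ with $v_{x_i}\in L^{p_i}(\R^n)$ for every $i$. Troisi's inequality \cite{Tro} states that
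\begin{equation}\label{troisi}
\|v\|_{L^{n/(s-1)}}\le c\prod_{i=1}^n\|v_{x_i}\|_{L^{p_i}}^{1/n}
\end{equation}
for $v\in C_0^\infty(\R^n)$. By cutting off and mollifying, it extends to bounded $v\in X$ that vanish outside a set of finite measure. Applying it to $\min\{(|v|-\epsilon)_+,1/\epsilon\}$ extends it to all of $X$. From \eqref{pstar} and \eqref{troisi} we obtain, for $v\in X$ and $k,\gamma>0$,
\begin{equation}\label{level}
\int_{\R^n}E(\nabla v)\,dx\le\gamma k
\quad\Longrightarrow\quad
|\{v\ge k\}|\le c(\gamma)\,k^{1-p_*}.
\end{equation}

\subsection{Flux-preserving dilations}
Suppose that $s>1$ and $q<p_*$, so that all $\beta_i$ in \eqref{gauge} are positive. By \eqref{pstar}, $\sum_i\beta_i=p_*-1$. Thus the box $K_r:=\{\|x\|<r\}=D_r(Q_1)$ has measure $2^nr^{p_*-1}$. The map
\[
(S_ru)(x):=r\,u(D_rx)
\]
is the case $k=1/r$, $\rho=r^{-p_*}$ of \eqref{scale}. It commutes with $u\mapsto u_\lambda$ and fixes the function $\|x\|^{-1}$. A change of variables gives, for each $i$,
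\begin{equation}\label{fluxscale}
\int A_i(\nabla S_ru)\,\eta_{x_i}\,dx=\int A_i(\nabla u)\,(\eta\circ D_{1/r})_{x_i}\,dx ,
\end{equation}
and the same holds with absolute values inside the integrals. In particular $\gamma(S_ru)=\gamma(u)$.

\section{Regularization}\label{sec:reg}

Given $\epsilon_1,\dots,\epsilon_n\in(0,1]$, let $\psi_i(t):=\frac1{p_i}(\epsilon_i^2+t^2)^{p_i/2}$ and consider the equation
\begin{equation}\label{PDEreg}
\sum_{i=1}^n\big(\psi_i'(v_{x_i})\big)_{x_i}=0 .
\end{equation}
The change of variables \eqref{scale} replaces $\epsilon_i$ by $\epsilon_i\rho^{-1/p_i}$, so it preserves this class of equations when $\rho\ge1$. Since $\psi_i''(t)\ge\min\{1,p_i-1\}(\epsilon_i^2+t^2)^{(p_i-2)/2}$, we have for $|t|\le L$
\begin{equation}\label{psi}
|\psi_i'(t)|\le c,\qquad \psi_i'(t)^2\le c\,\psi_i''(t),\qquad\text{and}\qquad
\psi_i''(t)\ge c^{-1}\ \text{ if }|t|\ge\tfrac14,
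\end{equation}
where $c=c(L)$ is independent of the $\epsilon_i$. We approximate as in \cite{LOS}.

\begin{proposition}\label{prop:approx}
Let $u$ be a solution in $Q_1$ with $\osc u\le1$, and let $B$ be the ball of radius $1/2$ about the origin. There is a sequence of solutions $u^\epsilon\in C^\infty(B)$ of \eqref{PDEreg}, with $\epsilon_1=\dots=\epsilon_n=\epsilon\to0$, such that $\osc_Bu^\epsilon\le1$ and $\nabla u^\epsilon\rightharpoonup\nabla u$ weakly in $L^{p_1}(B)$.
\end{proposition}

\begin{proof}
Let $U^\epsilon$ be the mollification of $u$ at scale $\epsilon$. The integrand $\sum_i\psi_i(\xi_i)$ is smooth with positive definite Hessian, and smooth data on a sphere satisfy the bounded slope condition. Therefore the corresponding functional has a minimizer $u^\epsilon$ among the Lipschitz functions equal to $U^\epsilon$ on $\partial B$, and $u^\epsilon$ is smooth in $B$; see \cite{Sta,Giu}. The maximum principle gives $\osc_Bu^\epsilon\le1$. By minimality,
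\[
\limsup_{\epsilon\to0}\mathfrak F(u^\epsilon;B)\le\lim_{\epsilon\to0}\sum_{i=1}^n\int_B\psi_i(U^\epsilon_{x_i})\,dx=\mathfrak F(u;B).
\]
Extend $u^\epsilon-U^\epsilon$ by zero. Along a sequence it converges weakly, together with its derivatives, to an admissible test function $\zeta$ supported in $\overline B$, and $\mathfrak F(u+\zeta;B)\le\mathfrak F(u;B)$. Since $\int A(\nabla u)\cdot\nabla\zeta\,dx=0$, strict convexity forces $\nabla\zeta=0$.
\end{proof}

\section{Caccioppoli-type inequality and the gradient bound}\label{sec:cacc}

No restriction is placed on the exponents in this section. In the next three lemmas, $v$ is a smooth solution of \eqref{PDEreg} in $Q_1$ such that
\begin{equation}\label{L}
|v_{x_i}|\le L:=2^q\qquad\text{for all }i,
\end{equation}
and $j\in\{1,\dots,n\}$ is arbitrary.

\begin{lemma}[Caccioppoli inequality]\label{lem:cacc}
For $h\ge1/4$ and $\eta\in C_0^\infty(Q_1)$,
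\[
\int_{\{v_{x_j}>h\}}v_{x_jx_j}^2\,\eta^2\,dx\le c\int_{\{v_{x_j}>h\}}|\nabla\eta|^2\,dx .
\]
\end{lemma}

\begin{proof}
Let $w:=(v_{x_j}-h)_+$, $a_i:=\psi_i''(v_{x_i})$ and $F:=(\psi_i'(v_{x_i}))_i$. Both $F$ and $F_{x_j}$ are divergence free. We test $\operatorname{div}F_{x_j}=0$ with $w\eta^2$, integrate by parts in $x_j$, and then use $\operatorname{div}F=0$:
\[
\begin{split}
\sum_{i=1}^n\int a_iw_{x_i}^2\eta^2\,dx&=-\int w\,F_{x_j}\cdot\nabla(\eta^2)\,dx\\
&=\int w_{x_j}F\cdot\nabla(\eta^2)\,dx+\int w\,F\cdot\nabla(\eta^2)_{x_j}\,dx\\
&=\int w_{x_j}F\cdot\nabla(\eta^2)\,dx-\int(\eta^2)_{x_j}F\cdot\nabla w\,dx .
\end{split}
\]
On $\{w>0\}$ we have $|F|\le c$, $a_j\ge c^{-1}$ and $F_i^2\le ca_i$ by \eqref{psi}. So the last two integrands are bounded by $c|\eta||\nabla\eta|(\sum_ia_iw_{x_i}^2)^{1/2}$, and they vanish a.e.\ outside $\{w>0\}$. Young's inequality and $a_j\ge c^{-1}$ give the claim.
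\end{proof}

This controls $v_{x_j}$ only along lines parallel to $e_j$. The next lemma passes from one such line to its neighbors.

\begin{lemma}[Mixed-direction estimate]\label{lem:mixed}
Let $0<h<l\le1$ and $0<r<R\le1$. If $v_{x_j}>l$ on a segment $I\subset Q_r$ of length $\ell$ parallel to $e_j$, then
\[
\ell\le\frac{4nL}{(l-h)(R-r)}\,\big|\{v_{x_j}>h\}\cap Q_R\big|^{1/n}.
\]
\end{lemma}

\begin{proof}
Write $I=[x,x+\ell e_j]$ and put $\omega:=(l-h)(R-r)\ell/(4nL)$, so that $\omega<R-r$. Let $z\perp e_j$ with $|z|_\infty<\omega$. Then $I+z\subset Q_R$, and
\[
\int_{I+z}v_{x_j}-\int_Iv_{x_j}=\big[v(x+\ell e_j+z)-v(x+\ell e_j)\big]-\big[v(x+z)-v(x)\big].
\]
By \eqref{L} the right-hand side is at least $-2nL\omega\ge-(l-h)\ell/2$. Hence $\int_{I+z}(v_{x_j}-h)\ge(l-h)\ell/2$. It follows that $v_{x_j}>h$ on a subset of $I+z$ of length at least $(l-h)\ell/(2L)\ge\omega$. Integrating in $z$, we get $|\{v_{x_j}>h\}\cap Q_R|\ge\omega^n$.
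\end{proof}

\begin{lemma}\label{lem:flat}
There is $\tau>0$, depending only on $n$ and the exponents, such that $\osc_{Q_1}v\le\tau$ implies $|v_{x_j}(0)|\le1/2$.
\end{lemma}

\begin{proof}
For $m\ge0$ set
\[
h_m:=\tfrac12-2^{-m-2},\qquad r_m:=\tfrac12+2^{-m-1},\qquad G_m:=\{v_{x_j}>h_m\}\cap Q_{r_m},\qquad Y_m:=|G_m| .
\]
Let $\ell_m$ be the supremum of the lengths of the segments in $G_{m+1}$ parallel to $e_j$. On such a segment $v_{x_j}>1/4$, so $\ell_m\le4\tau$. Lemma~\ref{lem:mixed} gives $\ell_m\le c4^mY_m^{1/n}$. Thus
\[
\ell_m^2\le c\,\tau\,4^mY_m^{1/n}.
\]
Take $\eta\in C_0^\infty(Q_{r_{m+1}})$ with $\eta=1$ on $Q_{r_{m+2}}$ and $|\nabla\eta|\le c2^m$, and let $w:=(v_{x_j}-h_{m+1})_+$. On a line parallel to $e_j$, each component of $\{w\eta\ne0\}$ has length at most $\ell_m$, and $w\eta$ vanishes at its endpoints. The one-dimensional Poincar\'e inequality, Lemma~\ref{lem:cacc} and \eqref{L} give
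\[
4^{-m-4}\,Y_{m+2}\le\int(w\eta)^2\,dx\le\ell_m^2\int(w\eta)_{x_j}^2\,dx\le c\,\ell_m^2\,4^mY_m .
\]
Therefore $Y_{m+2}\le c\,\tau\,64^mY_m^{1+1/n}$. Since $Y_0\le2^n$, induction shows that $Y_m\le2^n64^{-nm}$ for all even $m$ if $\tau$ is small enough. Hence $v_{x_j}\le1/2$ in $Q_{1/2}$. The same argument applies to $-v$.
\end{proof}

\begin{proposition}[Scale invariant gradient bound]\label{prop:grad}
If $u$ is a solution in $Q_{\mathbf r}(x_0)$ with $\osc u\le k$, then
\[
\sum_{i=1}^n|u_{x_i}|^{p_i}\le c\sum_{i=1}^n\Big(\frac k{r_i}\Big)^{p_i}\qquad\text{a.e.\ in }Q_{\mathbf r/2}(x_0).
\]
\end{proposition}

\begin{proof}
We apply \eqref{scale} about an arbitrary point of $Q_{\mathbf r/2}(x_0)$, with $\rho=\max_i(2k/r_i)^{p_i}$. It then suffices to prove that a solution $u$ in $Q_1$ with $\osc u\le1$ satisfies $|\nabla u|\le c$ a.e.\ in $Q_{a/2}$, where $a:=1/(4\sqrt n)$. By Proposition~\ref{prop:approx}, it is enough to do so for $u^\epsilon$.

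Let $d(x):=a-|x|_\infty$, and let $z$ be a maximum point of $d^q\max_i|u^\epsilon_{x_i}|^{p_i}$ in $\overline Q_a$. Put $d:=d(z)$ and $\rho:=\max_i|u^\epsilon_{x_i}(z)|^{p_i}$. We have to bound $d^q\rho$, so we may assume $d^q\rho\ge1$. Then $\rho\ge1$. With $k:=\frac d2\rho^{1/q}$ we have $\mathcal Q(z;k,\rho)\subset Q_{d/2}(z)$, and $|u^\epsilon_{x_i}|^{p_i}\le2^q\rho$ in this cube.

The function $v$ obtained from $u^\epsilon$ by \eqref{scale}, with center $z$, therefore satisfies \eqref{L}. Moreover $\osc_{Q_1}v\le1/k$, and $|v_{y_j}(0)|=1$ for some $j$. Lemma~\ref{lem:flat} gives $1/k>\tau$, that is, $d^q\rho<(2/\tau)^q$.
\end{proof}

\begin{lemma}[Compactness]\label{lem:comp}
Let $u_m$ be solutions that are defined and uniformly bounded on each compact subset of $\Omega$ for large $m$. Then a subsequence converges locally uniformly to a solution $u$ in $\Omega$. Its gradients are locally uniformly bounded and converge to $\nabla u$ in $L^1_{\loc}(\Omega)$.
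\end{lemma}

\begin{proof}
The gradient bound and the uniform convergence follow from Proposition~\ref{prop:grad}. For $0\le\eta\in C_0^\infty(\Omega)$, testing with $(u_m-u)\eta$ gives
\[
\int\mathcal D(\nabla u_m,\nabla u)\eta\,dx=-\int(u_m-u)A(\nabla u_m)\cdot\nabla\eta\,dx-\int\eta A(\nabla u)\cdot\nabla(u_m-u)\,dx\to0 .
\]
By \eqref{mono} the gradients converge in $L^1_{\loc}$, and we can pass to the limit in the equation.
\end{proof}

\section{The capacitary potential and the barrier}\label{sec:pot}

We call a function $v$ \emph{symmetric decreasing} if $v(x)\ge v(y)$ for all $x,y$ in its domain with $|x_i|\le|y_i|$ for every $i$. The first lemma does not require \eqref{range}.

\begin{lemma}\label{lem:U}
Let $s>1$. There is $U\in X$ with $0\le U\le1$ and $U=1$ on $Q_1$ that has the following properties.
\begin{itemize}
\item[(a)] In $\R^n\setminus\overline Q_1$, $U$ is a symmetric decreasing solution, and $U\to0$ at infinity.
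\item[(b)] There is $\gamma_0>0$ such that $\int A(\nabla U)\cdot\nabla\eta\,dx=\gamma_0$ for all $\eta\in X$ with $\eta=1$ on $Q_1$.
\item[(c)] $|\{U\ge k\}|\le ck^{1-p_*}$ for every $k>0$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{troisi} and strict convexity, $\mathfrak F(\,\cdot\,;\R^n)$ has a unique minimizer $U$ in the class $\{v\in X:v=1\text{ on }Q_1\}$. Truncation shows that $0\le U\le1$. We have $\int A(\nabla U)\cdot\nabla\zeta\,dx=0$ whenever $\zeta\in X$ vanishes on $Q_1$. In particular $U$ is a solution outside $\overline Q_1$.

The choice $\zeta=\eta-U$ gives (b) with $\gamma_0=\int E(\nabla U)\,dx$. For $0<k\le1$, (b) with $\eta=\min\{U,k\}/k$ gives $\int E(\nabla\min\{U,k\})\,dx=\gamma_0k$. So (c) follows from \eqref{level}. By Proposition~\ref{prop:grad}, $\nabla U$ is bounded outside $Q_2$. Together with (c), this shows that $U\to0$ at infinity.

By uniqueness $U$ is even in each variable. For the monotonicity we use polarization, see \cite{BS}. Let $t>0$, and let $U^*$ be the reflection of $U$ across $\{x_i=t\}$. Consider the function equal to $\max\{U,U^*\}$ on $\{x_i<t\}$ and to $\min\{U,U^*\}$ on $\{x_i>t\}$. It belongs to $X$ and equals $1$ on $Q_1$. It has the same energy as $U$, because the integrand is even in $\xi_i$. Hence it coincides with $U$, that is, $U\ge U^*$ on $\{x_i<t\}$. As $t$ and $i$ are arbitrary, $U$ is symmetric decreasing.
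\end{proof}

For the rest of this section we assume
\begin{equation}\label{sub}
s>1\qquad\text{and}\qquad q<p_* .
\end{equation}

\begin{lemma}\label{lem:conc}
For every $\Lambda\ge1$ there is $W=W(\Lambda)>2$ with the following property. If $u\ge0$ is a solution in $Q_{1/2}(x_0)$ and $u(x_0)\ge W$, then there are a point $y$ and a number $M\ge W$ such that
\[
y+\overline K_{\Lambda/M}\subset Q_{1/2}(x_0)\qquad\text{and}\qquad u\ge M/2\ \text{ on }y+\overline K_{\Lambda/M}.
\]
\end{lemma}

\begin{proof}
Let $N:=q/(p_*-q)$ and $d(x):=\frac14-|x-x_0|_\infty$. Let $y$ maximize $d^Nu$ in $\overline Q_{1/4}(x_0)$, and put $d:=d(y)$, $M:=u(y)$. Then $d^NM\ge4^{-N}W$, so $M\ge W$. Also $0\le u\le2^NM$ in $Q_{d/2}(y)$. Since $M/d\ge1$, Proposition~\ref{prop:grad} gives
\begin{equation}\label{conc1}
|u_{x_i}|\le c\,(M/d)^{q/p_i}\qquad\text{a.e.\ in }Q_{d/4}(y).
\end{equation}
By the choice of $N$,
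\[
(M/d)^q=M^{p_*}(d^NM)^{q-p_*}\le c\,M^{p_*}W^{q-p_*}.
\]
Hence the half-sides $\ell_i=(\Lambda/M)^{\beta_i}$ of $K_{\Lambda/M}$ satisfy
\[
\frac Md\,\ell_i\le\Big(\frac Md\Big)^{q/p_i}\ell_i\le c\,\Lambda^{\beta_i}W^{(q-p_*)/p_i}\,M .
\]
Because $q<p_*$, the factor in front of $M$ tends to $0$ as $W\to\infty$. For large $W$ we thus have $\ell_i<d/4$, and \eqref{conc1} gives $|u-M|\le M/2$ on $y+\overline K_{\Lambda/M}$.
\end{proof}

For $x_0\ne0$ let $T(x_0):=x_0+D_{\|x_0\|}(Q_{1/2})$. Note that $c^{-1}\|x_0\|\le\|x\|\le c\|x_0\|$ on $T(x_0)$.

\begin{lemma}\label{lem:upper}
Let $u\ge0$ be a solution in $T(x_0)$ such that $|\{u\ge k\}\cap T(x_0)|\le C_0k^{1-p_*}$ for all $k\ge\|x_0\|^{-1}$. Then $u(x_0)\le c(C_0)\|x_0\|^{-1}$.
\end{lemma}

\begin{proof}
The statement is invariant under $S_r$, so we may assume $\|x_0\|=1$. If $u(x_0)\ge W(\Lambda)$, Lemma~\ref{lem:conc} yields $M>2$ with
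\[
2^n(\Lambda/M)^{p_*-1}\le C_0(M/2)^{1-p_*}.
\]
This is false if $\Lambda$ is large in terms of $C_0$.
\end{proof}

\begin{proposition}\label{prop:Gamma}
Assume \eqref{sub}. There is a symmetric decreasing solution $\Gamma$ in $\R^n\setminus\{0\}$ such that $\gamma(\Gamma)=1$ and
\begin{equation}\label{twosided}
c^{-1}\|x\|^{-1}\le\Gamma(x)\le c\|x\|^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
Lemmas~\ref{lem:U}(c) and~\ref{lem:upper} give $U(x)\le c\|x\|^{-1}$ for large $\|x\|$. Since $U\le1$, this holds for all $x$. The functions $S_rU$ obey the same bound and are solutions outside $\overline K_{1/r}$. By Lemma~\ref{lem:comp}, along a sequence $r\to\infty$ they converge to a symmetric decreasing solution $\Gamma$ in $\R^n\setminus\{0\}$ with $0\le\Gamma\le c\|x\|^{-1}$. By Lemma~\ref{lem:U}(b) and \eqref{fluxscale}, $\gamma(\Gamma)=\gamma_0>0$.

Suppose that the lower bound fails. Then there are points $x^m\ne0$ with $\|x^m\|\Gamma(x^m)\le m^{-2}$. Put $r_m:=m\|x^m\|$ and $z^m:=D_{1/r_m}x^m$, so that
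\[
\|z^m\|=1/m\qquad\text{and}\qquad(S_{r_m}\Gamma)(z^m)\le1/m .
\]
By Lemma~\ref{lem:comp}, a subsequence of $S_{r_m}\Gamma$ converges to a solution in $\R^n\setminus\{0\}$ with flux $\gamma_0$. Each $S_{r_m}\Gamma$ is symmetric decreasing, so the limit vanishes at every point whose coordinates are all nonzero. By continuity it vanishes identically, which contradicts $\gamma_0>0$.

Finally we replace $\Gamma$ by $\Gamma_\lambda$ with $\lambda^{n-1}\gamma_0=1$. This only changes the constants in \eqref{twosided}.
\end{proof}

Since $\Gamma$ is symmetric decreasing, for each $x\ne0$
\begin{equation}\label{foliation}
\lambda\longmapsto\Gamma_\lambda(x)/\lambda=\Gamma(x/\lambda)\quad\text{is positive and nondecreasing on }(0,\infty).
\end{equation}

\section{Proof of the main theorem}\label{sec:main}

We first prove a normalized upper bound in the range \eqref{range}. Then we construct entire solutions outside that range.

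\begin{proposition}\label{prop:sup}
Assume \eqref{range}. There are $R,W>1$, depending only on $n$ and the exponents, such that every nonnegative solution in $Q_R$ with $u(0)\le1$ satisfies $u\le W$ in $Q_{1/2}$.
\end{proposition}

\begin{proof}
{\bf Step 1 (adding variables).}
Regard $u$ as a function of one more variable, on which it does not depend, and assign the exponent $q$ to that variable. Then $u$ is still a solution, both sides of \eqref{range} are unchanged, and $s$ increases by $1/q$. After finitely many such steps we have $s>1$. In that case \eqref{range} is equivalent to $q<p_*$, so we may assume \eqref{sub}.

{\bf Step 2 (comparison).}
By \eqref{twosided} and \eqref{foliation}, we can fix $\lambda\ge1$ and $b\ge3$ such that
\[
3\|x\|^{-1}\le\Gamma_\lambda(x)\le b\|x\|^{-1}.
\]
Let $W=W(2b)$ be given by Lemma~\ref{lem:conc}, and let $R:=2+\max_ib^{\beta_i}$. Suppose that $u(x_0)\ge W$ for some $x_0\in Q_{1/2}$. Then there are $y\in Q_1$ and $M>2$ such that $u\ge M/2$ on $y+\overline K_{2b/M}$. Consider the ring
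\[
\mathcal R:=\{x:\ 2b/M<\|x-y\|<b\}\Subset Q_R .
\]
On its inner boundary $\Gamma_\lambda(\cdot-y)\le M/2\le u$. On its outer boundary $\Gamma_\lambda(\cdot-y)-1\le0\le u$. The comparison principle gives $u\ge\Gamma_\lambda(\cdot-y)-1$ in $\mathcal R$.

Now $\|y\|<1$, and the origin is not in $y+\overline K_{2b/M}$ because $u(0)\le1<M/2$. Thus $0\in\mathcal R$, and $u(0)\ge3-1=2$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:entire}
If \eqref{range} fails, there is a solution $v$ in $\R^n$ with
\[
0\le v(x)\le e^{4|x_n|},\qquad v(0)=1,\qquad v(-e_n)\ge2 .
\]
\end{proposition}

\begin{proof}
The failure of \eqref{range} means that $s\ge1+(n-1)/q$. Hence $s>1$ and $q\ge p_*$. Let $U$ be given by Lemma~\ref{lem:U}.

{\bf Step 1 (the profile along the axis).}
For $t>1$ set $f(t):=U(te_n)$. By Lemma~\ref{lem:U}(a), $f$ is nonincreasing and
\begin{equation}\label{axis}
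0\le U(x)\le f(x_n)\qquad\text{for }x_n>1 .
\end{equation}
Moreover $f\not\equiv0$, since otherwise the Sobolev function $U$ would jump from $1$ to $0$ across a face of $Q_1$.

The function $f$ is convex. Indeed, let $1<t_1<t_2$, and let $l$ be the affine function that agrees with $f$ at $t_1$ and $t_2$. Then $l(x_n)$ is a nonnegative solution in the slab $\{t_1<x_n<t_2\}$. By \eqref{axis} it dominates $U$ on the boundary of the slab. Since $U\to0$ at infinity, the comparison principle gives $f\le l$ on $[t_1,t_2]$.

Let $g\ge0$ be minus the right derivative of $f$. Convexity and $0\le f\le1$ give $(t-1)g(t)\le1$. Therefore
\[
\kappa_\epsilon:=\sup_{t>1}\frac{(t-1)g(t)}{f(t)+\epsilon}
\]
is finite for each $\epsilon>0$, and it does not decrease as $\epsilon\downarrow0$.

{\bf Step 2 (failure of doubling).}
We claim that $\kappa_\epsilon\to\infty$ as $\epsilon\to0$. Otherwise there is $\kappa$ such that $(t-1)g\le\kappa f$, so $(t-1)^\kappa f(t)$ is nondecreasing. Then $f>0$ everywhere, and $f(1+r)\le2^\kappa f(1+2r)$ for all $r>0$.

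Fix $r>0$ and put
\[
x_0:=(1+2r)e_n,\qquad k:=f(1+2r)\in(0,1],\qquad\rho:=(k/r)^q .
\]
The last half-side of $\mathcal Q(x_0;k,\rho)$ equals $r$. By \eqref{axis}, $0\le U\le2^\kappa k$ in this box, while $U(x_0)=k$. Proposition~\ref{prop:grad} shows that $U\ge k/2$ in $\mathcal Q(x_0;\sigma k,\rho)$, with $\sigma>0$ independent of $r$. From Lemma~\ref{lem:U}(c) and \eqref{pstar} we get
\[
(2\sigma)^nk^{n-qs}r^{qs}=|\mathcal Q(x_0;\sigma k,\rho)|\le c\,k^{n-sp_*}.
\]
Since $q\ge p_*$ and $k\le1$, it follows that $r^{qs}\le Ck^{s(q-p_*)}\le C$. This is impossible for large $r$, and the claim is proved.

{\bf Step 3 (rescaling).}
Choose $t_\epsilon>1$ at which the quotient defining $\kappa_\epsilon$ is at least $\kappa_\epsilon/2$. Put
\[
k:=f(t_\epsilon)+\epsilon,\qquad\ell:=k/g(t_\epsilon),\qquad\rho:=(k/\ell)^q ,
\]
so that $t_\epsilon-1\ge\ell\kappa_\epsilon/2$. If $t>t_\epsilon-\ell\kappa_\epsilon/4$, then $t-1>\ell\kappa_\epsilon/4$, and hence
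\begin{equation}\label{logder}
\frac{g(t)}{f(t)+\epsilon}\le\frac4\ell .
\end{equation}
Let $v^\epsilon$ be obtained from $U+\epsilon$ by \eqref{scale} with $x_0=t_\epsilon e_n$. Then $x_n=t_\epsilon+\ell y_n$, and $v^\epsilon$ is a solution in $\{y_n>-\kappa_\epsilon/4\}$. In this half-space \eqref{axis} and \eqref{logder} give $0\le v^\epsilon\le e^{4|y_n|}$.

The function $t\mapsto v^\epsilon(te_n)$ is convex, with value $1$ and right derivative $-1$ at $t=0$. So $v^\epsilon(-e_n)\ge2$ as soon as $\kappa_\epsilon>4$. By Step 2 the half-spaces exhaust $\R^n$, and Lemma~\ref{lem:comp} provides the required solution as a limit of $v^\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i)$\Rightarrow$(ii). Let $k>u(x_0)$ and $\rho:=\max_i(Rk/r_i)^{p_i}$, with $R$ from Proposition~\ref{prop:sup}. The function $v$ in \eqref{scale} is a nonnegative solution in $Q_R$ with $v(0)\le1$. Hence $v\le W$ in $Q_{1/2}$, and by Proposition~\ref{prop:grad} its Lipschitz constant in $Q_{1/4}$ is at most $c$. Thus $|u_{x_i}(x_0)|^{p_i}\le c\rho$ for each $i$. Letting $k\downarrow u(x_0)$ gives \eqref{CY}.

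(ii)$\Rightarrow$(iii). By \eqref{scale} we may assume $x_0=0$ and $k=\rho=1$. The function $u$ is locally Lipschitz, hence differentiable a.e. Estimate \eqref{CY} with $r_i=1/2$ gives $|\nabla u|\le c$ a.e.\ in $\{u<2\}\cap Q_{1/2}$. So $\min\{u,2\}$ is $c$-Lipschitz in $Q_{1/2}$, and $1/2\le u\le3/2$ in $Q_\sigma$ for a suitable $\sigma$.

(iii)$\Rightarrow$(iv). Subtracting a constant, we may assume $\inf u=0$. If $u(x_0)>0$ for some $x_0$, we apply (iii) and let $\rho\to0$. This gives $u\ge u(x_0)/c$ in $\R^n$, a contradiction.

(iv)$\Rightarrow$(i). This is Proposition~\ref{prop:entire}.
\end{proof}

\section{Isolated singularities}\label{sec:sing}

In this section we assume \eqref{sub}, and $\Gamma$ is the function from Proposition~\ref{prop:Gamma}. The argument of \cite{KV} for the $p$-Laplacian uses the strong comparison principle, which is false for \eqref{PDE}. We replace it by a rigidity lemma for the whole family $\Gamma_\lambda$.

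Let $v,w$ be solutions in an open set $\Omega$, and put $\mu[v,w]:=\operatorname{div}A(\nabla\max\{v,w\})$. Let $\theta_\epsilon(t):=\min\{t_+/\epsilon,1\}$ and $\eta\in C_0^\infty(\Omega)$. Testing both equations with $\theta_\epsilon(v-w)\eta$, we find
\begin{equation}\label{riesz}
\frac1\epsilon\int_{\{0<v-w<\epsilon\}}\mathcal D(\nabla v,\nabla w)\,\eta\,dx
=-\int\theta_\epsilon(v-w)\big(A(\nabla v)-A(\nabla w)\big)\cdot\nabla\eta\,dx .
\end{equation}
As $\epsilon\to0$, the right-hand side tends to $\langle\mu[v,w],\eta\rangle$. Hence $\mu[v,w]$ is a nonnegative Radon measure in $\Omega$.

\begin{lemma}\label{lem:rigid}
Let $v\ge0$ and $w>0$ be solutions in $\R^n\setminus\{0\}$, with $w$ symmetric decreasing. If $\mu[v,w_\lambda]=0$ for every $\lambda>0$, then $v=w_\lambda$ for some $\lambda\ge0$, where $w_0:=0$.
\end{lemma}

\begin{proof}
Property \eqref{foliation} holds for $w$. So for each $x\ne0$ there is a unique $h(x)\ge0$ with $v(x)=w_{h(x)}(x)$. Fix $0<\lambda_1<\lambda_2$ and $0\le\eta\in C_0^\infty(\R^n\setminus\{0\})$, and set
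\[
h_\epsilon(x):=\lambda_1+\int_{\lambda_1}^{\lambda_2}\theta_\epsilon\big(v(x)-w_\lambda(x)\big)\,d\lambda .
\]
As $\epsilon\to0$, $h_\epsilon$ converges pointwise and boundedly to $\min\{\max\{h,\lambda_1\},\lambda_2\}$.

For $\lambda'>\lambda\ge\lambda_1$ we have $w_{\lambda'}(x)-w_\lambda(x)\ge(\lambda'-\lambda)\,w(x/\lambda_1)$. Thus, for $x\in\operatorname{supp}\eta$, the set of $\lambda\in[\lambda_1,\lambda_2]$ with $0<v(x)-w_\lambda(x)<\epsilon$ has length at most $C\epsilon$. The gradients of $v$ and $w_\lambda$ are bounded on $\operatorname{supp}\eta$, uniformly for $\lambda\in[\lambda_1,\lambda_2]$. By \eqref{mono}, for every $\tau>0$,
\[
\int|\nabla h_\epsilon|\,\eta\,dx\le C\tau+C(\tau)\int_{\lambda_1}^{\lambda_2}\bigg(\frac1\epsilon\int_{\{0<v-w_\lambda<\epsilon\}}\mathcal D(\nabla v,\nabla w_\lambda)\,\eta\,dx\bigg)d\lambda .
\]
By \eqref{riesz} and the hypothesis, the expression in parentheses is uniformly bounded and tends to $0$ for each $\lambda$. Therefore $\nabla h_\epsilon\to0$ in $L^1_{\loc}$. Since $\R^n\setminus\{0\}$ is connected, $\min\{\max\{h,\lambda_1\},\lambda_2\}$ is constant a.e. As $\lambda_1,\lambda_2$ are arbitrary, $h$ is constant a.e., and the claim follows by continuity.
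\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
We prove (b) for the function $\Gamma$ of Proposition~\ref{prop:Gamma}, and then deduce (a). Let $u\ge0$ be a solution in $Q_{3a}\setminus\{0\}$ and put $\gamma:=\gamma(u)$. Fix $\eta\in C_0^\infty(Q_{2a})$ with $0\le\eta\le1$ and $\eta=1$ on $Q_a$. Fix also $k_0>\max\{u(x):a/2\le|x|_\infty\le2a\}$.

{\bf Step 1 (removability and upper bound).}
For large $\rho$ choose a smooth function $0\le\chi_\rho\le1$ that vanishes near $0$, equals $1$ outside $\mathcal Q(0;1,\rho)$, and satisfies $|(\chi_\rho)_{x_i}|\le c\rho^{1/p_i}$. Then
\begin{equation}\label{cap0}
\int E(\nabla\chi_\rho)\,dx\le c\rho^{1-s}\to0\qquad\text{as }\rho\to\infty .
\end{equation}
Let $k>k_0$. Testing with $(k-u)_+(\eta\chi_\rho)^q$ and using Young's inequality and \eqref{cap0}, we see that $E(\nabla u)$ is integrable on $\{u<k\}\cap Q_a$. Next we test with $\eta\chi_\rho\min\{(k-u)_+,k-k_0\}$. The term containing $\nabla\chi_\rho$ is supported in $\{u<k\}$, so it tends to $0$ by H\"older's inequality and \eqref{cap0}. We obtain
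\begin{equation}\label{energy}
\int_{\{k_0<u<k\}\cap Q_a}E(\nabla u)\,dx=\gamma\,(k-k_0).
\end{equation}
In particular $\gamma\ge0$.

If $\gamma=0$, then \eqref{energy} gives $u\le k_0$ in $Q_a\setminus\{0\}$, and so $E(\nabla u)\in L^1(Q_a)$. A point is removable for Sobolev functions, since $n\ge2$. Testing with $\zeta\chi_\rho$, $\zeta\in C_0^\infty(Q_a)$, and using \eqref{cap0}, we conclude that $u$ is a solution in $Q_a$.

From now on let $\gamma>0$. The function $\min\{(u-k_0)_+,k-k_0\}$, extended by zero outside $Q_a$, belongs to $X$. By \eqref{level} and \eqref{energy}, $|\{u\ge k\}\cap Q_a|\le Ck^{1-p_*}$ for $k\ge2k_0$. Lemma~\ref{lem:upper} gives $u(x)\le C\|x\|^{-1}$ near $0$. Hence, as $r\to0$, the functions $S_ru$ are locally uniformly bounded in $\R^n\setminus\{0\}$. So are their gradients, by Proposition~\ref{prop:grad}. The same is true of $S_r\Gamma_\lambda$ for each $\lambda>0$.

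{\bf Step 2 (finite mass).}
Fix $\lambda>0$ and a smooth function $0\le\chi\le1$ that vanishes near $0$ and equals $1$ outside $Q_1$. By \eqref{fluxscale} and the gradient bounds of Step 1, the numbers
\[
\big\langle\mu[u,\Gamma_\lambda],\,\eta\cdot(\chi\circ D_{1/r})\big\rangle
\]
stay bounded as $r\to0$. Thus $\mu[u,\Gamma_\lambda]$ has finite mass in $Q_a\setminus\{0\}$. Using \eqref{fluxscale} again, we get for every $\zeta\in C_0^\infty(\R^n\setminus\{0\})$
\begin{equation}\label{vanish}
\big\langle\mu[S_ru,S_r\Gamma_\lambda],\zeta\big\rangle=\big\langle\mu[u,\Gamma_\lambda],\zeta\circ D_{1/r}\big\rangle\to0\qquad\text{as }r\to0 .
\end{equation}

{\bf Step 3 (blow-up).}
Let $r_m\to0$. By Lemma~\ref{lem:comp}, along a subsequence $S_{r_m}u\to v$ and $S_{r_m}\Gamma\to w$. The limits are solutions in $\R^n\setminus\{0\}$ with fluxes $\gamma$ and $1$. Moreover $w$ is symmetric decreasing and satisfies \eqref{twosided}.

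For each $\lambda>0$, the gradients of $\max\{S_{r_m}u,S_{r_m}\Gamma_\lambda\}$ converge locally in measure to $\nabla\max\{v,w_\lambda\}$; on $\{v=w_\lambda\}$ this holds because $\nabla v=\nabla w_\lambda$ a.e.\ there. So \eqref{vanish} gives $\mu[v,w_\lambda]=0$. By Lemma~\ref{lem:rigid}, $v=w_\lambda$ for some $\lambda\ge0$, and comparing fluxes shows that $\lambda^{n-1}=\gamma$.

This value of $\lambda$ does not depend on the sequence. Hence $S_ru-S_r\Gamma_\lambda\to0$ uniformly on $\{\|x\|=1\}$ as $r\to0$. In view of \eqref{twosided}, this proves (b).

{\bf Step 4 (uniqueness).}
Let $u\ge0$ be a solution in $\R^n\setminus\{0\}$ that has flux $1$ and tends to $0$ at infinity. By (b) and \eqref{foliation}, for each $\lambda>1$ we have $\Gamma_{1/\lambda}\le u\le\Gamma_\lambda$ near the origin. The comparison principle extends these inequalities to $\R^n\setminus\{0\}$. Letting $\lambda\downarrow1$ gives $u=\Gamma$. In particular $S_r\Gamma=\Gamma$ for every $r>0$, which completes the proof of (a).
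\end{proof}

\end{document}
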